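\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks

\begin{document}

\title[Optimal symmetry for second-order CKN inequalities]
{On the second-order Caffarelli-Kohn-Nirenberg type inequalities: classification of solutions, optimal symmetry region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 35J30, 35B53, 26D10}
\thanks{{\em Key words and phrases.} Second-order Caffarelli-Kohn-Nirenberg inequality; Weighted fourth-order equation; Felli-Schneider curve; Liouville theorem}

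\begin{abstract}
We study nonnegative solutions of the weighted fourth-order equation
\[
\dv\big(|x|^{\alpha}\nabla(|x|^{-\beta}\dv(|x|^\alpha\nabla u))\big)
=|x|^\beta u^{\frac{N+4-2\alpha+3\beta}{N-4+2\alpha-\beta}}
\quad\mbox{in}\quad\mathbb{R}^N\setminus\{0\},
\]
where $N\geq5$ and $\alpha-2<\beta<\frac{N}{N-2}\alpha$. On and below the Felli-Schneider curve, we prove that every solution which is bounded near the origin is radial and explicit. No energy bound and no condition at infinity is assumed, and the range of parameters is optimal. As a consequence, we obtain the sharp constant and all extremal functions of the associated second-order Caffarelli-Kohn-Nirenberg type inequality in this range, which proves a conjecture of Deng and Tian.
\end{abstract}

\maketitle

\section{{\bfseries Introduction and main results}}

\subsection{Caffarelli-Kohn-Nirenberg inequality}

We begin with the first-order inequality of Caffarelli, Kohn and Nirenberg \cite{CKN84} (CKN for short). For $N\geq3$, $\alpha>2-N$ and $\alpha-2\leq\beta\leq\frac{N}{N-2}\alpha$, it can be written as
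\begin{equation}\label{ckn1}
\int_{\mathbb{R}^N}|x|^\alpha|\nabla u|^2\mathrm{d}x\geq
C\left(\int_{\mathbb{R}^N}|x|^\beta|u|^{\frac{2(N+\beta)}{N-2+\alpha}}\mathrm{d}x\right)^{\frac{N-2+\alpha}{N+\beta}},
\quad\forall u\in C_0^\infty(\mathbb{R}^N).
\end{equation}
In the interior of this range extremal functions exist \cite{CW01}, and their symmetry is decided by the {\em Felli-Schneider curve}
\[
\beta_{\mathrm{FS}}(\alpha):=-N+\sqrt{N^2+\alpha^2+2(N-2)\alpha}.
\]
Felli and Schneider \cite{FS03} showed that they are not radial when $\beta>\beta_{\mathrm{FS}}(\alpha)$. For $\beta\leq\beta_{\mathrm{FS}}(\alpha)$, Dolbeault, Esteban and Loss \cite{DEL16} proved that all positive finite energy solutions of the Euler-Lagrange equation are radial. Further classification results for that equation are in \cite{CMR25,CP24}.

For $N\geq5$, Deng and Tian \cite{DT23} introduced the second-order counterpart of \eqref{ckn1}:
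\begin{equation}\label{ckn2}
\int_{\mathbb{R}^N}|x|^{-\beta}|\dv(|x|^\alpha\nabla u)|^2\mathrm{d}x\geq
\mathcal{S}_{N,\alpha,\beta}\left(\int_{\mathbb{R}^N}|x|^\beta|u|^{q+1}\mathrm{d}x\right)^{\frac{2}{q+1}},
\quad\forall u\in\mathcal{D}^{2,2}_{\alpha,\beta}(\mathbb{R}^N).
\end{equation}
Here $\mathcal{S}_{N,\alpha,\beta}$ is the best constant, $\mathcal{D}^{2,2}_{\alpha,\beta}(\mathbb{R}^N)$ is the completion of $C_0^\infty(\mathbb{R}^N)$ in the norm given by the left side, and
\begin{equation}\label{par}
\sigma:=\frac{2+\beta-\alpha}{2},\qquad n:=\frac{N+\beta}{\sigma},\qquad q:=\frac{n+4}{n-4}.
\end{equation}
The Euler-Lagrange equation for nonnegative functions is
\begin{equation}\label{el}
\dv\big(|x|^{\alpha}\nabla(|x|^{-\beta}\dv(|x|^\alpha\nabla u))\big)=|x|^\beta u^q,\quad u\geq0
\quad\mbox{in}\quad\mathbb{R}^N\setminus\{0\}.
\end{equation}
It has the radial solutions $U_\lambda(x)=\lambda^{\sigma(n-4)/2}U(\lambda x)$, $\lambda>0$, where
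\[
U(x)=\big[\sigma^4n(n-4)(n^2-4)\big]^{\frac{n-4}{8}}\big(1+|x|^{2\sigma}\big)^{-\frac{n-4}{2}}.
\]
The symmetry breaking half of the first-order picture carries over.

\begin{proposition}[\cite{DT23}]\label{propsb}
Let $N\geq5$, $\alpha>0$ and $\beta_{\mathrm{FS}}(\alpha)<\beta<\frac{N}{N-2}\alpha$. Then no extremal function of \eqref{ckn2} is radial.
\end{proposition}

In the other direction, Deng and Tian \cite[Theorem 1.3]{DT24} classified the regular solutions of \eqref{el} on the segment $\alpha=0$, $-2<\beta<0$. From this they deduced that the extremal functions of \eqref{ckn2} are the multiples of $U_\lambda$ when $2-N<\alpha\leq0$, $\alpha-2<\beta\leq\frac{N}{N-2}\alpha$ and $(\alpha,\beta)\neq(0,0)$, see \cite[Theorem 1.9]{DT24}. They conjectured that the extremal functions remain radial for $\alpha>0$ and $\alpha-2<\beta\leq\beta_{\mathrm{FS}}(\alpha)$.

Our main result classifies the solutions of \eqref{el}, minimizing or not, in the optimal two-dimensional region.

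\begin{theorem}\label{thmmain}
Assume that $N\geq5$ and $\alpha-2<\beta<\frac{N}{N-2}\alpha$. Consider solutions $u\in C^4(\mathbb{R}^N\setminus\{0\})$ of \eqref{el} such that
\begin{equation}\label{origin}
|x|^{\frac{N-4+2\alpha-\beta}{2}}u(x)\to0\quad\mbox{as}\quad x\to0.
\end{equation}
\begin{itemize}
\item[(i)] If $\beta\leq\beta_{\mathrm{FS}}(\alpha)$, then $u\equiv0$ or $u=U_\lambda$ for some $\lambda>0$.
\item[(ii)] If $\beta>\beta_{\mathrm{FS}}(\alpha)$, then there is such a solution which is positive and not radial.
\end{itemize}
\end{theorem}

Part (i) is the new statement, while (ii) comes from Proposition \ref{propsb}. Condition \eqref{origin} holds whenever $u$ is bounded near the origin. It cannot be weakened to boundedness of the left side, because a positive multiple of $|x|^{-(N-4+2\alpha-\beta)/2}$ solves \eqref{el}. For $\alpha\leq0$ the hypothesis in (i) holds automatically. For $\alpha>0$ we have $\beta_{\mathrm{FS}}(\alpha)<\frac{N}{N-2}\alpha$, so the next theorem contains the whole conjecture, including the curve itself.

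\begin{theorem}\label{thmckn}
Assume that $N\geq5$, $\alpha-2<\beta<\frac{N}{N-2}\alpha$ and $\beta\leq\beta_{\mathrm{FS}}(\alpha)$. Then
\[
\mathcal{S}_{N,\alpha,\beta}=\sigma^{4-\frac4n}\,n(n-4)(n^2-4)
\left(\frac{\pi^{N/2}\,\Gamma(n/2)^2}{\Gamma(N/2)\,\Gamma(n)}\right)^{\frac4n},
\]
and equality holds in \eqref{ckn2} exactly for $u=AU_\lambda$ with $A\in\mathbb{R}$ and $\lambda>0$.
\end{theorem}

\begin{remark}\rm
(1) The borderline $\beta=\frac{N}{N-2}\alpha$ is not covered by Theorem \ref{thmmain}. Extremal functions on this line are treated in \cite{DT23,DT24}.

(2) By \cite[Lemma 5.1]{DT24}, the substitution $u=|x|^{2+\beta-\alpha}v$ turns the singular CKN inequality of that paper into \eqref{ckn2} with $\beta$ replaced by $2\alpha-\beta-4$. Hence Theorem \ref{thmckn} also extends \cite[Theorem 1.11]{DT24} to $\alpha>0$ and $2\alpha-4-\beta_{\mathrm{FS}}(\alpha)\leq\beta<\alpha-2$.

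(3) Fan, Li and Zhang \cite{FLZ26} recently found the symmetry region for extremal functions of the first-order $L^p$ CKN inequality, by proving a weighted isoperimetric inequality up to the Felli-Schneider threshold. We expect that their inequality and Talenti's comparison principle \cite{Ta76} give another route to Theorem \ref{thmckn}. Such an argument only concerns minimizers, so it would not give Theorem \ref{thmmain}. We do not use \cite{FLZ26}.
\end{remark}

\subsection{Rigidity on cylinders}

We obtain Theorem \ref{thmmain} from a more general statement. Let $M$ be a closed connected Riemannian manifold with Laplacian $\Delta$. On $\mathcal{C}=\mathbb{R}\times M$ put
\[
A_\pm:=-\partial_t^2\pm2\partial_t-\Delta+\frac{n(n-4)}{4},\qquad c_n:=\frac{n(n-4)(n^2-4)}{16}.
\]

\begin{theorem}\label{thmcyl}
Assume that $d=\dim M\geq4$, that $n>d+1$ is a real number, and that
\begin{equation}\label{ric}
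\Ric_M\geq\frac{(d-1)(n-1)}{d}.
\end{equation}
Let $\varphi\in C^4(\mathcal{C})$ satisfy $\varphi\geq0$, $\varphi\not\equiv0$ and
\begin{equation}\label{cyl}
A_+A_-\varphi=c_n\varphi^{\frac{n+4}{n-4}}\quad\mbox{in}\quad\mathcal{C},\qquad
\lim_{t\to-\infty}\max_M\varphi(t,\cdot)=0.
\end{equation}
Then $\varphi=(\cosh(t-t_0))^{-\frac{n-4}{2}}$ for some $t_0\in\mathbb{R}$.
\end{theorem}

\begin{remark}\rm
We describe the proof and the origin of its ingredients. Equation \eqref{cyl} is a constant $Q$-curvature equation on a weighted cone of effective dimension $n$. Our starting point is the fourth-order analogue of Obata's identity \cite{Ob71}, due to Gursky \cite{Gu97} and V\'etois \cite{Ve24}; see also Case \cite{Ca24} and Li and Wei \cite{LW24}. Li, Wu and Zhou \cite{LWZ26} used an identity of this kind to classify finite energy solutions on complete manifolds with $\Ric\geq0$.

Those arguments use the pointwise nonnegativity of a Bochner term, called $k$ below. On our cone this would require $\Ric_M\geq n-2$, which is strictly stronger than \eqref{ric}. For the second-order equation, Dolbeault, Esteban and Loss \cite{DEL16} overcame the same obstacle by showing that $k$ has a nonnegative integral against a power of the solution. In the fourth-order identity, however, $k$ is also multiplied by a scalar curvature $J$ and by a squared gradient $G$.

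We remove the factor $J$ by adding a second identity (Proposition \ref{propid}), and we control the resulting cubic term by a pointwise lower bound for $J$ (Lemma \ref{lemJ}). The main new ingredient is an integral inequality for $Gk$ under \eqref{ric} alone (Proposition \ref{propkey}). Bochner's formula on the sphere is also combined with gradient-dependent multipliers in \cite{FLZ26}, for a second-order problem.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec2} contains bounds for solutions of \eqref{cyl}. The integral identity and the lower bound for $J$ are derived in Section \ref{sec3}, and the inequalities for $k$ in Section \ref{sec4}. Theorem \ref{thmcyl} is proved in Section \ref{sec5}, and Theorems \ref{thmmain} and \ref{thmckn} in Section \ref{sec6}.

\section{{\bfseries A priori estimates}}\label{sec2}

In Sections \ref{sec2}--\ref{sec5} the hypotheses of Theorem \ref{thmcyl} are in force, so that $n>5$. The operators $\nabla$, $\dv$, $\Delta$ act on $M$, and $D=(\partial_t,\nabla)$. We write
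\[
m=n-1,\quad j=\frac{n-4}{2},\quad q=\frac{n+4}{n-4},\quad
L_0=\partial_t^2+(n-2)\partial_t+\Delta,\quad L=e^{-2t}L_0.
\]
Then $qj=j+4$, and for every function $H$,
\begin{equation}\label{conj}
-L(e^{-jt}H)=e^{-(j+2)t}A_-H,\qquad -L(e^{-(j+2)t}H)=e^{-(j+4)t}A_+H.
\end{equation}
Moreover,
\begin{equation}\label{expo}
A_-e^{\tau t}=(j-\tau)(j+2+\tau)e^{\tau t},\qquad A_+e^{\tau t}=(j+2-\tau)(j+\tau)e^{\tau t}.
\end{equation}
For small $\tau>0$, $\cosh(\tau t)$ is a supersolution of $A_\pm$ which tends to infinity at both ends. Therefore the comparison principle holds for bounded functions, on $\mathcal{C}$ and on every half cylinder $\{t\leq T\}$.

\begin{lemma}\label{lembd}
The function $\varphi$ is positive, smooth and bounded in $C^{4,1/2}(\mathcal{C})$. Furthermore, $\psi:=A_-\varphi\geq0$ and $|D^i\varphi|\leq C\varphi$ for $i\leq3$.
\end{lemma}

\begin{proof}
Suppose that $H=\varphi^{(q-1)/4}$ is unbounded. We use the doubling argument of \cite{PQS07}. For each $l\geq1$ there is a point $x_l$ with $H(x_l)\geq l^2$ and $H\leq2H(x_l)$ on the ball of radius $l/H(x_l)$ about $x_l$. Indeed, otherwise we could construct a Cauchy sequence along which $H$ tends to infinity. By interior elliptic estimates, a subsequence of the functions $\varphi(\exp_{x_l}(\,\cdot\,/H(x_l)))/\varphi(x_l)$ converges to a solution $W\geq0$ of $\Delta^2W=c_nW^q$ in $\mathbb{R}^{d+1}$ with $W(0)=1$. Since $n>d+1$, we have $1<q<\frac{d+5}{d-3}$. In this range the only nonnegative entire solution is zero, by Lin \cite[Theorem 1.4]{Li98}. This is a contradiction.

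Thus $\varphi$ is bounded, and interior $L^r$ and Schauder estimates bound it in $C^{4,1/2}$. As $\psi$ is bounded and $A_+\psi\geq0$, we get $\psi\geq0$.

Let $\Sigma_r=\{|t-t_1|<r\}$. Regard \eqref{cyl} as a linear equation with the bounded potential $c_n\varphi^{q-1}$. Interior estimates for it, followed by the weak Harnack inequality \cite[Theorem 8.18]{GT} for $A_-\varphi\geq0$, give
\[
\|\varphi\|_{C^3(\Sigma_1)}\leq C\|\varphi\|_{L^1(\Sigma_2)}\leq C\inf_{\Sigma_1}\varphi
\]
with $C$ independent of $t_1$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{lemend}
Let $u=e^{-jt}\varphi$ and $v=e^{-(j+2)t}\psi$. For $t\leq0$,
\[
C^{-1}\leq u\leq C,\qquad |v|+|Dv|\leq C,\qquad |Du|+|D^2u|\leq Ce^{t/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau=(j+1)/q\in(0,j)$ and $\Phi=e^{\tau t}+\varepsilon$ with $\varepsilon>0$. By \eqref{expo}, $A_\pm\Phi\geq c_0\Phi$ with $c_0>0$ independent of $\varepsilon$. Choose $T$ such that $c_n\varphi^{q-1}\leq c_0^2/2$ for $t\leq T$. Let $X_1,X_2$ be the suprema of $\varphi/\Phi$ and $\psi/\Phi$ on $\{t\leq T\}$, which are finite. Comparison gives
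\[
X_1\leq C_T+X_2/c_0,\qquad X_2\leq C_T+c_0X_1/2.
\]
So $X_1$ is bounded independently of $\varepsilon$, and hence $\varphi^q\leq Ce^{(j+1)t}$ for $t\leq0$.

Using \eqref{expo} and comparison on $\{t\leq0\}$, we now obtain in turn
\[
\psi\leq Ce^{(j+1)t},\qquad \varphi\leq C(2e^{jt}-e^{(j+1)t}),\qquad \psi\leq C(2e^{(j+2)t}-e^{(j+4)t}).
\]
Also $\varphi\geq C^{-1}e^{jt}$, because $A_-e^{jt}=0\leq A_-\varphi$. Together with the interior gradient estimate for $A_+\psi=c_n\varphi^q$, this proves the first two bounds.

By \eqref{conj}, $L_0u=-e^{2t}v$. In particular $Du$ is bounded for $t\leq0$. The mean $\bar u(t)$ of $u$ over $M$ satisfies $(e^{(n-2)t}\bar u')'=O(e^{nt})$, whence $\bar u=u_0+O(e^{2t})$ for a constant $u_0$. By \eqref{ric} and Lichnerowicz's theorem, the first nonzero eigenvalue of $-\Delta$ is at least $m$. Thus $g(t)=\|u-\bar u\|_{L^2(M)}$ satisfies
\[
g''+(n-2)g'-mg\geq-Ce^{2t}\quad\mbox{where }g>0.
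\]
The operator on the left multiplies $e^{\tau t}$ by $(\tau-1)(\tau+m)$. So for large $C'$ and every $\varepsilon>0$, the function $g-C'e^{t/2}-\varepsilon e^{-t}$ has no positive maximum on $(-\infty,0]$. Hence $\|u-u_0\|_{L^2(M)}\leq Ce^{t/2}$. Interior Schauder estimates for $L_0(u-u_0)=-e^{2t}v$ give the last bound.
\end{proof}

\section{{\bfseries An integral identity of Obata-V\'etois type}}\label{sec3}

Put $p=\varphi^{-1/j}$ and $P=e^tp$. We use the first-order quantities
\[
s=p+p_t,\qquad \xi=(s,\nabla p)=e^{-t}DP,\qquad \zeta=\frac{\xi}{p},\qquad F=|\nabla p|^2,\qquad G=|\xi|^2=s^2+F,
\]
and the second-order quantities
\[
h=\Delta p,\qquad a=p_{tt}-p-\frac hm,\qquad b=\nabla p_t,\qquad y=\frac an+\frac hm.
\]
Since $p_{tt}+h=p+ny$, we have $L_0P=ne^t(s+y)$. Define
\begin{align}
J&=np(s+y)-\frac n2G=p(p_{tt}+h)+\frac{n-2}{2}p^2-\frac n2|Dp|^2,\qquad V=DJ,\label{defJ}\\
k&=\frac mna^2+2|b|^2+|\nabla^2p|^2-\frac{h^2}{m}+\Ric(\nabla p,\nabla p)-(m-1)F,\label{defk}\\
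Z&=(Z_0,Z')=\Big(\frac mnas+b\cdot\nabla p,\ \ sb+\nabla^2p\,\nabla p-y\nabla p\Big).\label{defZ}
\end{align}
The divergence of a vector field $X=(X_0,X')$ with respect to the measure $\mathrm{d}\nu=e^{-t}p^{-m}\mathrm{d}t\,\mathrm{dvol}_M$ is
\[
\Div X=\partial_tX_0+\dv X'+(n-2)X_0-m\,\zeta\cdot X.
\]

\begin{lemma}\label{lempt}
Let $\varphi$ be any positive $C^4$ function. Put $Q=j^{-1}\varphi^{-q}A_+A_-\varphi$ and $c=\frac{n^2-4}{2n}$. Then
\begin{gather}
DG=2Z+\Big(\frac2nJ+G\Big)\zeta,\qquad \Div\zeta=\frac{1}{p^2}\Big(J-\frac n2G\Big),\label{i1}\\
\Div Z=k+\frac mnV\cdot\zeta,\label{i2}\\
\Div V+V\cdot\zeta+2k=\frac{cJ^2-Q}{p^2}.\label{i3}
\end{gather}
\end{lemma}

\begin{proof}
From $s_t=s+y+\frac mna$ and $\nabla s=\nabla p+b$ we get $DG=2Z+2(s+y)\xi$, which is the first formula in \eqref{i1}. The second follows from $\zeta=D\log P$ and $L_0P/P=(J+\frac n2G)/p^2$.

Differentiating \eqref{defZ} and commuting derivatives on $M$, we find
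\begin{align*}
\partial_tZ_0&=\frac mn\Big[a_ts+a\Big(s+y+\frac mna\Big)\Big]+|b|^2+\nabla p_{tt}\cdot\nabla p,\\
\dv Z'&=b\cdot\nabla p+|b|^2+sh_t+|\nabla^2p|^2+\Ric(\nabla p,\nabla p)+\nabla(h-y)\cdot\nabla p-yh.
\end{align*}
Hence $\partial_tZ_0+\dv Z'+(n-2)Z_0=k+m(Dy\cdot\xi+Z_0+F)$. On the other hand, \eqref{defJ} gives $V\cdot\xi=np(Dy\cdot\xi+Z_0+F)-nZ\cdot\xi$. These two relations prove \eqref{i2}.

For any $\tau$ and any function $H$,
\[
L(P^{-\tau}H)=P^{-\tau-2}\Big[p^2(L_0H-2\tau\zeta\cdot DH)-\tau\Big(J+\Big(\frac n2-\tau-1\Big)G\Big)H\Big].
\]
Let $K=J+G$. The choice $\tau=j$, $H=1$ gives
\begin{equation}\label{K}
-L(P^{-j})=jP^{-n/2}K.
\end{equation}
Now take $\tau=n/2$, $H=K$. Using \eqref{conj} and $\Div DK=L_0K-m\zeta\cdot DK$, we get
\[
Q=-p^2(\Div DK-\zeta\cdot DK)+\frac n2(J^2-G^2).
\]
By \eqref{i1} and \eqref{i2}, $\Div DG=2k+(2V+DG)\cdot\zeta+(\frac2nJ^2-\frac n2G^2)/p^2$. Substituting this yields \eqref{i3}.
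\end{proof}

For a solution of \eqref{cyl} we have $Q=cJ_0^2$, where $J_0:=n/2$. We write $f=J-J_0$.

We next justify integration by parts. Let $\Theta=e^{-t/2}$ for $t\leq0$ and $\Theta=p$ for $t>0$. Lemmas \ref{lembd} and \ref{lemend} give
\[
C^{-1}\leq\Theta\leq Cp,\qquad |\xi|+|a|+|b|+|\nabla^2p|\leq C\Theta,\qquad |J|+|V|\leq C\Theta^2.
\]
For $t\leq0$ we have used here $P=u^{-1/j}$ and $J=j^{-1}P^{n/2}v-G$, which is \eqref{K}. Since $m>4$, we also have $\Theta^4e^{-t}p^{-m}\leq Ce^{-|t|}$. Consequently,
\begin{equation}\label{ibp}
\int_{\mathcal{C}}\Div X\,\mathrm{d}\nu=0\quad\mbox{whenever}\quad |X|+|\Div X|\leq C\Theta^4.
\end{equation}
All the vector fields and integrands in the rest of Sections \ref{sec3}--\ref{sec5} are $O(\Theta^4)$. There we abbreviate $\int_{\mathcal{C}}H\,\mathrm{d}\nu$ to $\int H$.

\begin{proposition}\label{propid}
Every solution as in Theorem \ref{thmcyl} satisfies
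\begin{equation}\label{main}
\int\Big[c_1|V|^2+c_2V\cdot Z+(c_3+G)k+c_4(J+J_0)\frac{f^2}{p^2}\Big]=0,
\end{equation}
where
\[
c_1=\frac{n^2+n-4}{n(n-2)},\quad c_2=\frac{n^2+4n-8}{n(n-2)},\quad c_3=\frac{n^2-2}{2(n-1)},\quad c_4=\frac{(n^2-2)(n+2)}{2n^2}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lempt},
\begin{align*}
&\Div\Big[\Big(J-\frac n2G\Big)V-c(J^2-J_0^2)\zeta\Big]=|V|^2-nV\cdot Z-(2+2c)JV\cdot\zeta+(nG-2J)k,\\
&\Div(JZ)=V\cdot Z+Jk+\frac mnJV\cdot\zeta,\\
&\Div\Big(fV+\frac nmfZ\Big)=|V|^2+\frac nmV\cdot Z-\frac{n-2}{m}fk+c(J+J_0)\frac{f^2}{p^2}.
\end{align*}
The first line plus $\frac{n^2+2n-4}{m}$ times the second has right side
\[
|V|^2+\frac{3n-4}{m}V\cdot Z+\Big(\frac{n^2-2}{m}J+nG\Big)k.
\]
Adding $\frac{n^2-2}{n-2}$ times the third line replaces $Jk$ by $J_0k$. Divide by $n$ and apply \eqref{ibp}.
\end{proof}

The last term in \eqref{main} requires a lower bound for $J$. Under nonnegative curvature one has $J\geq0$, see \cite{FWX15,LWZ26,Ve24}. Here the curvature term in \eqref{defk} is only bounded below by $-\delta F$, where
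\[
\delta:=\frac{m-d}{d}\in\Big(0,\frac{n-5}{4}\Big],
\]
and we prove a weaker bound. The deformation in the proof goes back to Gursky and Malchiodi \cite{GM15}.

\begin{lemma}\label{lemJ}
We have $J\geq-\kappa p^2$ on $\mathcal{C}$, where $\kappa:=\frac{2\delta}{n-4}\leq\frac{n-5}{2(n-4)}$.
\end{lemma}

\begin{proof}
For $\lambda>0$, form $p$ and $J$ from $\varphi+\lambda$ in place of $\varphi$, and let $\iota(\lambda)=\inf_{\mathcal{C}}J/p^2$. By Lemma \ref{lembd} and \eqref{defJ}, $\iota$ is continuous and tends to $\frac{n-2}{2}$ as $\lambda\to\infty$. It suffices to show that $\iota$ never equals $-\kappa$, and then let $\lambda\to0$.

Suppose that $\iota(\lambda)=-\kappa$. Replacing $\varphi$ by a $C^4_{\mathrm{loc}}$ limit of its translates in $t$, we may assume that the infimum is attained. The limit is nonnegative and still solves the differential equation, so $Q>0$ for $\varphi+\lambda$. Thus $J+\kappa p^2\geq0$, with equality at some point. Consider the operator
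\[
\mathcal{E}H:=\Div DH+\zeta\cdot DH=H_{tt}+\Delta H-(n-2)\frac{Dp\cdot DH}{p}.
\]
By \eqref{defJ}, $\mathcal{E}(p^2)=2J-(n-2)p^2-(n-6)|Dp|^2$. Put $g=|Dp|^2/p^2$ and $\hat y=y/p$. At the point of equality, \eqref{i3} gives
\begin{equation}\label{touch}
0\leq p^{-2}\mathcal{E}(J+\kappa p^2)<-\frac{2k}{p^2}+(c-2)\kappa^2-\kappa\big[(n-6)g+n-2\big],
\end{equation}
and \eqref{defJ} gives $g=1+2\hat y+2\kappa/n$.

Note that $n+\delta=m+m/d\leq5m/4$. By $|\nabla^2p|^2\geq h^2/d$ and the Cauchy-Schwarz inequality,
\[
k\geq\frac mna^2+\frac\delta mh^2-\delta F\geq\frac{mn\delta}{n+\delta}y^2-\delta F\geq\delta p^2(4\hat y^2-g).
\]
Insert this in \eqref{touch}, use $2\delta=(n-4)\kappa$ and divide by $\kappa$. We obtain
\[
0<4\hat y-(n-4)(1+4\hat y^2)+\frac{(n-2)^2}{2n}\kappa
\leq(n-5)\Big[\frac{(n-2)^2}{4n(n-4)}-1\Big]<0,
\]
where we used $4\hat y\leq1+4\hat y^2$. This contradiction proves the lemma.
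\end{proof}

\section{{\bfseries Weighted curvature inequalities}}\label{sec4}

This section uses \eqref{ric} and \eqref{ibp}, but not the equation. Set
\begin{equation}\label{consts}
\rho=\frac{m}{m-1},\qquad \vartheta=\frac{m-d}{m(d-1)}\leq\frac{m-4}{3m},\qquad \eta=\frac{m-d}{m(d+2)}\leq\frac{m-4}{6m}.
\end{equation}
These numbers are positive, and $\delta=\frac{d+2}{d}m\eta\leq\frac32m\eta$.

At each point choose an orthonormal frame of $M$ with $\nabla p=p_1e_1$ and $p_1\geq0$. Denote the components of $b$ and $\nabla^2p$ by $b_i$ and $p_{il}$, and put
\[
R=h-p_{11},\qquad w=p_{11}-\frac{R}{d-1},\qquad \tilde w=p_{11}-\frac{R}{m-1}.
\]
Then $\tilde w=w+\rho\vartheta R$ and $p_{11}-h/m=\tilde w/\rho$.

Let $Y=h\nabla p-\nabla^2p\,\nabla p$. Bochner's formula reads $\dv Y=h^2-|\nabla^2p|^2-\Ric(\nabla p,\nabla p)$. We have
\[
|\nabla^2p|^2\geq p_{11}^2+\frac{R^2}{d-1}+2\sum_{i\geq2}p_{1i}^2,\qquad
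\frac1m+\vartheta=\frac{1+\vartheta}{d},\qquad (1+\vartheta)\frac{d-1}{d}=\frac1\rho.
\]
Together with \eqref{ric}, these give two lower bounds:
\begin{align}
k&\geq\frac mna^2+2|b|^2+2\sum_{i\geq2}p_{1i}^2+\frac{\tilde w^2}{\rho}+\rho\vartheta R^2-\frac32m\eta F,\label{k1}\\
k-\vartheta\dv Y&\geq\frac mna^2+2|b|^2+2\sum_{i\geq2}p_{1i}^2+\frac{w^2}{\rho}.\label{k2}
\end{align}
In \eqref{k2} the curvature term is $(1+\vartheta)\Ric(\nabla p,\nabla p)-(m-1)F$, and \eqref{ric} is exactly the condition that makes it nonnegative.

Since $Y\cdot\nabla p=FR$ and $\dv(F\nabla p)=F(R+3p_{11})$,
\begin{equation}\label{cubic}
\vartheta\,Y\cdot\nabla p=\eta\dv(F\nabla p)-3\eta Fw.
\end{equation}
Finally, for a vector field $X$ tangent to $M$, integration by parts takes the form
\begin{equation}\label{ibpM}
\int\Psi\dv X=\int\Big(m\Psi\frac{\nabla p}{p}-\nabla\Psi\Big)\cdot X.
\end{equation}

The first inequality is a form of the estimate in \cite{DEL16}. We include its short proof.

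\begin{lemma}\label{lemdel}
We have $\displaystyle\int k\geq\frac58mn\eta\int\frac{F^2}{p^2}$.
\end{lemma}

\begin{proof}
By \eqref{cubic} and two applications of \eqref{ibpM},
\[
\vartheta\int\dv Y=m\eta\int\Big(\frac{nF^2}{p^2}-\frac{3Fw}{p}\Big).
\]
Add the integral of \eqref{k2} and minimize in $w$. This gives $\int k\geq m\eta(n-\frac94m\rho\eta)\int F^2/p^2$, and $\rho\eta\leq\frac16$.
\end{proof}

The second inequality is the core of the paper.

\begin{proposition}\label{propkey}
Let $\gamma=\frac{n^2}{2(n-1)(n-2)}$. Then
\[
\int\big(Gk-\gamma|Z|^2\big)\geq\frac{4m\eta}{n}\int\Big(\frac F9-J\Big)\frac{F^2}{p^2}.
\]
\end{proposition}

\begin{proof}
We split
\[
Gk=s^2(k-\vartheta\dv Y)+Fk+\vartheta s^2\dv Y
\]
and integrate only the last term by parts. Put
\[
S=\frac{sF}{p},\qquad z=\frac{p_1F}{p},\qquad B=b\cdot\nabla p=b_1p_1,\qquad T=mS-2F.
\]

\noindent{\bfseries Step I: Integration by parts.}
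Let $\Psi=ms^2/p-2s$. From \eqref{ibpM}, \eqref{cubic} and $\nabla s=\nabla p+b$,
\begin{align}
\vartheta\int\big(s^2\dv Y+2s\,b\cdot Y\big)&=\vartheta\int\Psi\,Y\cdot\nabla p
=\eta\int\big[\Psi\dv(F\nabla p)-3swT\big]\nonumber\\
&=\eta\int\big[mnS^2-4mSF+2F^2-2(T+F)B-3swT\big].\label{s1}
\end{align}
We need two more identities. Applying \eqref{ibp} to the field $(F^2,0)$ gives
\begin{equation}\label{s2}
\int mSF=\int\big[(m-1)F^2+4FB\big].
\end{equation}
Applying it to $(0,F^2\nabla p/p)$ gives $\int zp_1(h+4p_{11})=n\int z^2$. Here
\[
h+4p_{11}=(m+4)\frac hm+\frac{4\tilde w}{\rho},\qquad \frac hm=\frac{J}{np}+\frac{G}{2p}-s-\frac an,
\]
the latter by \eqref{defJ}. Therefore
\begin{equation}\label{s3}
\int\Big(\frac{S^2}{2}-SF\Big)=\int\Big(E-\frac{JF^2}{np^2}\Big),\quad
E:=\frac{m-2}{2(m+4)}z^2+zp_1\Big(\frac an-\frac{4\tilde w}{\rho(m+4)}\Big).
\end{equation}
Now write
\[
mnS^2-4mSF=\frac1\rho\big(T^2+4mSF-4F^2\big)+4m\Big(\frac{S^2}{2}-SF\Big)
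\]
in \eqref{s1}, and use \eqref{s2} and \eqref{s3}. We arrive at
\[
\int\big(Gk-\gamma|Z|^2\big)=\int I-\frac{4m\eta}{n}\int\frac{JF^2}{p^2},
\]
where
\begin{align*}
I={}&s^2(k-\vartheta\dv Y)+Fk-\gamma|Z|^2-2\vartheta s\,b\cdot Y+4m\eta E\\
&+\eta\Big[\frac{T^2}{\rho}-T(2B+3sw)+\Big(\frac{4(m-2)}{\rho}+2\Big)F^2+\Big(\frac{16}{\rho}-2\Big)FB\Big].
\end{align*}
Since $z^2=F^3/p^2$, it remains to prove the pointwise bound $I\geq\frac{4m\eta}{9n}z^2$.

\medskip
\noindent{\bfseries Step II: Splitting the integrand.}
In our frame,
\[
Z_0=\frac mnas+b_1p_1,\qquad Z_1=sb_1+p_1\Big(\frac{\tilde w}{\rho}-\frac an\Big),\qquad Z_i=sb_i+p_1p_{1i}\quad(i\geq2),
\]
and $b\cdot Y=p_1(b_1R-\sum_{i\geq2}b_ip_{1i})$. Expanding the squares and using $\tilde w=w+\rho\vartheta R$, we obtain the identity
\begin{align}
\frac nm(Z_0^2+Z_1^2)={}&G\Big(\frac mna^2+2b_1^2\Big)+\frac{s^2w^2+F\tilde w^2}{\rho}+2\vartheta sb_1p_1R\nonumber\\
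&-\frac1\rho(b_1p_1-sw)^2-\frac1\rho\Big(sb_1-p_1a-\frac{p_1\tilde w}{m}\Big)^2.\label{kato}
\end{align}
Let
\[
\omega:=1-\frac mn\gamma=\frac{m-3}{2(m-1)}.
\]
Insert \eqref{k1}, \eqref{k2} and \eqref{kato} in $I$. Discard the two squares coming from the second line of \eqref{kato}, and also the term $\omega\frac mns^2a^2$. Then $I\geq I_1+I_2+I_3+I_4$, with
\begin{align*}
I_1&=\sum_{i\geq2}\Big[2G(b_i^2+p_{1i}^2)-\gamma(sb_i+p_1p_{1i})^2+2\vartheta sp_1b_ip_{1i}\Big],\\
I_2&=2\omega(sb_1)^2-2(2-\omega)\vartheta(sb_1)(p_1R)+\rho\vartheta(p_1R)^2,\\
I_3&=2\omega B^2+\frac\omega\rho s^2w^2+\eta\Big[\frac{T^2}{\rho}-T(2B+3sw)\Big]\\
&\qquad+\frac\eta m\Big[\frac{5m^2-20m+16}{2}F^2+2(7m-8)FB\Big],\\
I_4&=\omega F\Big(\frac mna^2+\frac{\tilde w^2}{\rho}\Big)+4m\eta E.
\end{align*}

\noindent{\bfseries Step III: The four quadratic forms.}
We use \eqref{consts} repeatedly, and write $x=m-4>0$.

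Since $\gamma\leq\frac{25}{24}$ and $\vartheta\leq\frac13$,
\[
I_1\geq\Big(2-\gamma-\frac\vartheta2\Big)G\sum_{i\geq2}(b_i^2+p_{1i}^2)\geq0.
\]

Next, $2-\omega=\frac{3m-1}{2(m-1)}<\frac32\rho$ and $\frac94\rho\vartheta\leq\frac{3(m-4)}{4(m-1)}<2\omega$. Hence $(2-\omega)^2\vartheta\leq2\omega\rho$, which means that $I_2\geq0$.

In $I_3$, minimization in $T$ gives
\[
\eta\Big[\frac{T^2}{\rho}-T(2B+3sw)\Big]\geq-\rho\eta\Big(B+\frac32sw\Big)^2\geq-\frac{m-4}{6(m-1)}\big(4B^2+3s^2w^2\big).
\]
As $5m^2-20m+16>0$, minimization in $F$ bounds the last term of $I_3$ from below by
\[
-\frac{(m-4)(7m-8)^2}{3m^2(5m^2-20m+16)}B^2\geq-\frac13B^2.
\]
The last inequality holds because
\[
m^2(5m^2-20m+16)-(m-4)(7m-8)^2=5x^4+x(11x^2-24x+48)+256>0.
\]
Since $\frac{2(m-4)}{3(m-1)}+\frac13=2\omega$ and $\frac{m-4}{2(m-1)}\leq\frac{m-3}{2m}=\frac\omega\rho$, we conclude that $I_3\geq0$.

Finally, minimizing $I_4$ in $p_1a$ and $p_1\tilde w$ gives
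\begin{align*}
I_4&\geq4m\eta z^2\Big[\frac{m-2}{2(m+4)}-\frac{m\eta}{\omega}\Big(\frac{1}{mn}+\frac{16}{\rho(m+4)^2}\Big)\Big]\\
&\geq4m\eta z^2\Big[\frac{m-2}{2(m+4)}-\frac{(m-4)(m-1)}{3(m-3)}\cdot\frac{17m+8}{n(m+4)^2}\Big]\\
&=4m\eta z^2\Big[\frac{1}{9n}+\frac{9x^4+40x^3-67x^2-214x+592}{18n(m-3)(m+4)^2}\Big].
\end{align*}
The last numerator equals
\[
(9x^4-67x^2+125)+40(x^3-6x+6)+26x+227.
\]
It is positive for $x>0$, since $67^2<36\cdot125$ and $x^3-6x\geq-4\sqrt2$. Thus $I_4\geq\frac{4m\eta}{9n}z^2$, as required.
\end{proof}

\section{{\bfseries Symmetry of solutions}}\label{sec5}

\noindent{\bf\em Proof of Theorem \ref{thmcyl}}.
We estimate the terms of \eqref{main}, again with $x=n-5>0$. First,
\[
n^3(3n^2+6n-16)-2(n-1)(n^2+4n-8)^2=x^5+17x^4+90x^3+178x^2+149x+173>0.
\]
This says that $c_2^2<4\gamma(c_1-\frac14)$, so
\begin{equation}\label{f1}
c_1|V|^2+c_2V\cdot Z\geq\frac14|V|^2-\gamma|Z|^2.
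\end{equation}

Next we derive a Hardy inequality. For $X=\frac m2\zeta-(\frac{n-2}{2},0)$, formula \eqref{i1} gives
\[
\Div X+|X|^2=\frac{mJ}{2p^2}-\frac{mG}{4p^2}-\frac{(n-2)^2}{4}.
\]
Since $V=Df$, expanding $\int|V-fX|^2\geq0$ and applying \eqref{ibp} to $f^2X$ yields
\[
\int|V|^2\geq\int\Big[\frac{(n-2)^2}{4}-\frac{mJ}{2p^2}\Big]f^2.
\]
Let $c_5=c_4-\frac m8$, so that $\frac{3n+5}{8}\leq c_5\leq\frac{3n+9}{8}$. We have $c_5\kappa\leq\frac{(n-2)^2}{16}$, because
\[
(n-2)^2(n-4)-(3n+9)(n-5)=x^3+(4x^2-9x+9)>0.
\]
Write $f_+=\max\{f,0\}$. We use Lemma \ref{lemJ} where $J<0$, and $Jf^2\geq f_+^3$ where $J\geq0$. This gives
\begin{equation}\label{f2}
\int\Big[\frac14|V|^2+c_4\frac{Jf^2}{p^2}\Big]\geq\int\Big[\frac{(n-2)^2}{16}+c_5\frac{J}{p^2}\Big]f^2\geq c_5\int\frac{f_+^3}{p^2}.
\end{equation}

Now combine \eqref{main}, \eqref{f1}, \eqref{f2}, Lemma \ref{lemdel} and Proposition \ref{propkey}. With $J=f+\frac n2$, we obtain
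\begin{align}
0\geq{}&m\eta\Big(\frac58nc_3-2\Big)\int\frac{F^2}{p^2}+c_4J_0\int\frac{f^2}{p^2}\nonumber\\
&+\int\frac{1}{p^2}\Big[c_5f_+^3+\frac{4m\eta}{n}\Big(\frac{F^3}{9}-fF^2\Big)\Big].\label{f3}
\end{align}
Maximizing in $F\geq0$ shows that $fF^2-F^3/9\leq12f_+^3$. Moreover,
\[
\frac{48m\eta}{n}\leq\frac{8(n-5)}{n}\leq\frac{3n+5}{8}\leq c_5,
\]
since $3n^2-59n+320$ has no real root. So the last integral in \eqref{f3} is nonnegative. The coefficients of the first two integrals are positive, and therefore $F\equiv0$ and $J\equiv n/2$.

Thus $p$ depends only on $t$, and \eqref{i3} gives $k=0$, that is, $p''=p$. Then \eqref{defJ} becomes $p^2-(p')^2=1$. Hence $p=\cosh(t-t_0)$ for some $t_0$.
\qed

\section{{\bfseries Sharp second-order CKN type inequality}}\label{sec6}

Let $N\geq5$ and $\alpha-2<\beta<\frac{N}{N-2}\alpha$. In the notation \eqref{par} we have $\sigma>0$, $n>N$ and $\sigma(n-2)=N-2+\alpha$. Put $t=\sigma\log|x|$, and let $M$ be the round sphere of dimension $d=N-1$ and radius $\sigma$. In polar coordinates,
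\[
|x|^{-\beta}\dv(|x|^\alpha\nabla u)=\sigma^2Lu,\qquad |x|^\beta\mathrm{d}x=\sigma^{-1}e^{nt}\mathrm{d}t\,\mathrm{d}\theta,
\]
where the operators on the left are Euclidean and $\mathrm{d}\theta$ is the measure of the unit sphere. Write
\begin{equation}\label{ef}
u=(\sigma^4c_n)^{j/4}e^{-jt}\varphi.
\end{equation}
By \eqref{conj}, problem \eqref{el}--\eqref{origin} is equivalent to \eqref{cyl}. The function $U_\lambda$ corresponds to $\varphi=(\cosh(t+\sigma\log\lambda))^{-j}$.

Since $\Ric_M=(d-1)/\sigma^2$, condition \eqref{ric} reads $\sigma^2(n-1)\leq N-1$. Now $4\sigma^2(n-1)=(N+\beta)^2-(N-2+\alpha)^2$. So \eqref{ric} is equivalent to $\beta\leq\beta_{\mathrm{FS}}(\alpha)$. It holds whenever $\alpha\leq0$, because then $\sigma\leq\frac{N-2}{n-2}<\frac{N-1}{n-1}<1$.

The following lemma is standard, and we prove it for completeness.

\begin{lemma}\label{lemex}
The constant $\mathcal{S}_{N,\alpha,\beta}$ is attained. Every extremal function is a constant multiple of a positive solution of \eqref{el} which satisfies \eqref{origin}.
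\end{lemma}

\begin{proof}
Under \eqref{ef}, the quotient associated with \eqref{ckn2} becomes a constant multiple of $\|A_-\varphi\|_2^2/\|\varphi\|_{q+1}^2$, with unweighted norms on $\mathcal{C}$. We have
\[
\|A_-\varphi\|_2^2=\big\|\big(-\partial_t^2-\Delta+\tfrac{n(n-4)}{4}\big)\varphi\big\|_2^2+4\|\varphi_t\|_2^2,
\]
which is equivalent to the squared $H^2$ norm. The image of $C_0^\infty(\mathbb{R}^N)$ contains $C_0^\infty(\mathcal{C})$, and it lies in $H^2(\mathcal{C})$ because $j>0$. So $\mathcal{D}^{2,2}_{\alpha,\beta}(\mathbb{R}^N)$ corresponds to $H^2(\mathcal{C})$.

Note that $2<q+1<\frac{2N}{N-4}$. Summing the Sobolev inequality over the sets $\{l<t<l+1\}$, $l\in\mathbb{Z}$, gives
\[
\|\varphi\|_{q+1}^{q+1}\leq C\|\varphi\|_{H^2}^2\sup_l\|\varphi\|_{L^{q+1}(\{l<t<l+1\})}^{q-1}.
\]
By Rellich's theorem, suitable translates of a normalized minimizing sequence therefore have a nonzero weak limit. This limit is a minimizer by the Brezis-Lieb lemma \cite{BL83}. As the exponent is subcritical, elliptic regularity shows that every minimizer is of class $C^4$ and tends to zero uniformly as $|t|\to\infty$.

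Let $\varphi$ be a minimizer, and let $\tilde\varphi\in H^2(\mathcal{C})$ solve $A_-\tilde\varphi=|A_-\varphi|$. The maximum principle gives $\tilde\varphi\geq|\varphi|$ and $\tilde\varphi>0$. Minimality forces $\tilde\varphi=|\varphi|$. Hence $\varphi$ never vanishes, and a suitable multiple of it is a positive solution of \eqref{cyl}.
\end{proof}

\noindent{\bf\em Proof of Theorem \ref{thmmain}}.
Part (i) is Theorem \ref{thmcyl} after the change of variables \eqref{ef}. If $\beta>\beta_{\mathrm{FS}}(\alpha)$, then $\alpha>0$, and the solution given by Lemma \ref{lemex} is not radial by Proposition \ref{propsb}. This proves (ii).
\qed

\medskip
\noindent{\bf\em Proof of Theorem \ref{thmckn}}.
By Lemma \ref{lemex}, Theorem \ref{thmmain}(i) and scaling invariance, the extremal functions are exactly the nonzero multiples of the $U_\lambda$. Testing \eqref{el} with $U$ gives
\[
\mathcal{S}_{N,\alpha,\beta}^{n/4}=\int_{\mathbb{R}^N}|x|^\beta U^{q+1}\mathrm{d}x
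=\big[\sigma^4n(n-4)(n^2-4)\big]^{\frac n4}\,\frac{2\pi^{N/2}}{\sigma\,\Gamma(N/2)}\int_0^\infty\frac{r^{n-1}}{(1+r^2)^n}\mathrm{d}r.
\]
The last integral equals $\Gamma(n/2)^2/(2\Gamma(n))$, which gives the stated constant.
\qed

\end{document}
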